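# The trivial zero conjecture for twisted triple products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an elliptic curve over a totally real étale cubic algebra $K$, and let $p$ be an odd prime above which $E$ has good ordinary or multiplicative reduction. We prove Greenberg's trivial zero formula for the eight-dimensional Asai cube of $E$ and for all its Dirichlet twists. The prime $p$ may be inert or ramified in $K$, the tame conductor is arbitrary, and the twist need not be self-dual. The main tool is a formula which identifies the ordinary part of Garrett's local integral with a Tate integral over $K\otimes\mathbf Q_p$.

## 1. Introduction

This paper determines the leading term predicted at a trivial zero for the cyclotomic $p$-adic $L$-function of a twisted triple product. The zero can be simple, double or triple, and the $\mathscr L$-invariant depends on how $p$ decomposes in the cubic algebra. We first introduce the Galois representation, its Euler factor at $p$ and its $\mathscr L$-invariant.

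### 1.1. The Asai cube of an elliptic curve

Fix an odd prime $p$ and an isomorphism $\mathbf C\simeq\mathbf C_p$. Let $K$ be a product of totally real fields with $[K:\mathbf Q]=3$. Let $E$ be an elliptic curve over $K$, that is, one elliptic curve over each factor. It is modular by [BCDT, FLS, DNS]. We assume throughout:

> **(ord)** $E$ has good ordinary or multiplicative reduction at every prime $\mathfrak p\mid p$ of $K$.

Let $\omega$ be any Dirichlet character, and put
$$V=\operatorname{As}\big(H^1_{\text{ét}}(E)\big)(2)\otimes\omega ,$$
where $\operatorname{As}$ is tensor induction from $K$ to $\mathbf Q$. The central point $s=0$ of $L(V,s)$ is critical. Fix a finite set $S$ of primes containing the divisors of $6p$, of the discriminant of $K$, and of the conductors of $E$ and $\omega$. We write $L^S$ for the Euler product outside $S$.

### 1.2. The modified Euler factor at $p$

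Let $r$ be the number of primes $\mathfrak p\mid p$. Denote by $d_{\mathfrak p}$, $f_{\mathfrak p}$, $\varpi_{\mathfrak p}$ and $\mathrm N_{\mathfrak p}$ the degree, the residue degree, a uniformizer and the norm of $K_{\mathfrak p}/\mathbf Q_p$. Let $\alpha=(\alpha_{\mathfrak p})$ be the unramified character of $K_p^\times$ which sends $\varpi_{\mathfrak p}$ to the unit root of Frobenius, or to $a_{\mathfrak p}(E)=\pm1$ in the multiplicative case. For a character $\nu$ of $\mathbf Q_p^\times$ put
$$\theta=\theta(\alpha,\nu)=\big((\nu\,\alpha|_{\mathbf Q_p^\times})\circ\mathrm N\big)\,\alpha^{-2},\qquad 
\gamma^+(s,\alpha,\nu)=\gamma(s+2,\nu\,\alpha|_{\mathbf Q_p^\times})\,\gamma(s+1,\theta).\tag{1.1}$$
Here $\gamma$ is Tate's gamma factor. Up to a Langlands constant, $\gamma^+(s,\alpha,\omega_p)$ is the gamma factor of the rank four Panchishkin subspace of $V$. Its inverse at $s=0$ is therefore the factor prescribed by Coates and Perrin-Riou [Co].

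Since $\alpha$ and $\theta$ take $p$-adic unit values, $\gamma^+(s,\alpha,\omega_p)^{-1}$ vanishes at $s=0$ to order exactly
$$e=\#\Sigma,\qquad \Sigma=\{\mathfrak p\mid p\ :\ \theta(\alpha,\omega_p)_{\mathfrak p}=1\}.$$
Removing the vanishing linear factors leaves
$$\mathcal E^+(V)=\lim_{s\to0}\ (1-p^s)^{-e}\,\gamma^+(s,\alpha,\omega_p)^{-1}\neq0 .$$

### 1.3. The $\mathscr L$-invariant

If $E$ is multiplicative at $\mathfrak p$, with Tate period $q_{\mathfrak p}$, put
$$\mathscr L_{\mathfrak p}=\frac{\log_p\mathrm N_{\mathfrak p}q_{\mathfrak p}}{\operatorname{ord}_p\mathrm N_{\mathfrak p}q_{\mathfrak p}} .$$
We abbreviate a subscript $\mathfrak p_i$ to $i$. If $e>0$, then after numbering the primes we are in one of five cases (Lemma 6.1).

| Case | Degrees $(d_i)$ | Reduction | $\Sigma$ | $\mathscr L(V)$ |
|---|---|---|---|---|
| (a) | $(3)$ | multiplicative | $\{1\}$ | $\mathscr L_1$ |
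| (b) | $(1,2)$ | multiplicative at $\mathfrak p_1$ | $\{2\}$ | $\mathscr L_1$ |
| (c) | $(1,2)$ | multiplicative at both | $\{1,2\}$ | $\mathscr L_2^2$ |
| (d) | $(1,1,1)$ | multiplicative at $\mathfrak p_1$ only | $\subset\{2,3\}$ | $\mathscr L_1^{\,e}$ |
| (e) | $(1,1,1)$ | multiplicative at all three | $\{1,2,3\}$ | $\mathscr L_1\mathscr L_2\mathscr L_3$ |

The last column is Greenberg's invariant; see §6.5.

### 1.4. Statement of the main result

Let $\Gamma=1+p\mathbf Z_p$, and let $\langle\cdot\rangle:\mathbf Z_p^\times\to\Gamma$ be the projection. We regard a finite order character $\chi$ of $\Gamma$ as the idèle class character which is unramified outside $p$ and equals $\chi(\langle\cdot\rangle)$ on $\mathbf Z_p^\times$.

**Theorem A.** *Assume* (ord). *There are $\Omega\in\mathbf C^\times$ and a bounded measure $\mu$ on $\Gamma$ such that*
$$\int_\Gamma\chi\,d\mu=\gamma^+(0,\alpha,\chi_p\omega_p)^{-1}\,\frac{L^S(V\otimes\chi,0)}{\Omega}\tag{1.2}$$
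*for every $\chi$ of finite order. If $e>0$, the function $L_p(V,w)=\int_\Gamma z^w\,d\mu(z)$ vanishes to order at least $e$ at $w=0$, and*
$$\lim_{w\to0}\frac{L_p(V,w)}{w^e}=\mathscr L(V)\,\mathcal E^+(V)\,\frac{L^S(V,0)}{\Omega}.\tag{1.3}$$

Formula (1.3) is the trivial zero conjecture for $V$. For one elliptic curve over $\mathbf Q$ the conjecture is due to Mazur, Tate and Teitelbaum, and was proved by Greenberg and Stevens [GS]. Hilbert modular forms are treated in [Mo, Sp, BDJ], and the general conjecture is formulated in [Gr, Be].

The closest earlier result is that of Hsieh and Yamana [HY]. They prove (1.3) when $K=\mathbf Q^3$, $\omega=1$ and the three curves have square-free conductor. They also announce a construction of twisted triple product $p$-adic $L$-functions. To our knowledge, (1.3) has not been proved before for general $E$ when $K\ne\mathbf Q^3$. Cases (a)–(c) have no counterpart for $K=\mathbf Q^3$.

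**Remark 1.1.**

1. Condition (1.2) determines $\Omega\mu$, so (1.3) does not depend on the choice of period.
2. The Euler factors at $S\smallsetminus\{p\}$ are inverses of Iwasawa functions which vanish at no finite order character. Hence (1.3) also holds for the primitive $p$-adic $L$-function, taken in the fraction field of the Iwasawa algebra.
3. By [BDGP], $\mathscr L_{\mathfrak p}\ne0$ when $d_{\mathfrak p}=1$. So in cases (b), (d) and (e) the order of vanishing is exactly $e$ if and only if $L(V,0)\neq0$. We do not prove that $\mathscr L(V)\neq0$ in cases (a) and (c).

### 1.5. Outline of the proof

We use the Greenberg–Stevens method, with one weight variable for each $\mathfrak p\mid p$. The $p$-adic $L$-functions come from pulling back Siegel Eisenstein series of degree three. Only forms of weight two are needed, so no differential operators occur.

Twisting Fourier coefficients by characters of their off-diagonal entries goes back to Böcherer and Panchishkin [BP]. For $K=\mathbf Q^3$, the sections $f_J$ of §2.3, the resulting improved $p$-adic $L$-functions and the final linear algebra in case (e) are due to [HY].

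Three further ingredients are needed here.

- The off-diagonal part of a symmetric matrix is naturally an element of $K$. Proposition 2.1 expresses the zeta integral of an arbitrary section as a Mellin transform in this variable.
- A twist of the spherical section gives a function from which the same Euler factor has been removed twice. This replaces the quaternionic theta elements used in [HY] for case (d).
- We symmetrize the functions attached to $\omega$ and $\omega^{-1}$. This replaces arguments with root numbers.

Sections 2 and 3 contain the local computations. The family of Eisenstein series is built in §4. The $p$-adic $L$-functions and their functional equation are obtained in §5, and (1.3) is proved in §6.

### Notation

We write $\operatorname{tr}$, $\mathrm N$, $\mathfrak o$ and $\mathfrak d$ for the trace, norm, ring of integers and different of $K$ or of its completions. The standard character of $\mathbf A/\mathbf Q$ is $\psi$, and on $K$ we use $\psi\circ\operatorname{tr}$. Uniformizers correspond to geometric Frobenius elements. Right translation is $\rho$, and
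$$\mathbf n(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\quad \mathbf n^-(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix},\quad \mathbf t(a)=\begin{pmatrix}a&0\\0&1\end{pmatrix},\quad \mathbf w=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
The sign $\doteq$ means equality up to a positive constant depending only on Haar measures.

## 2. The local zeta integral: the $p$-adic case

### 2.1. Garrett's integral

Let $\operatorname{Sym}$ be the space of $\mathbf Q$-linear endomorphisms of $K$ which are self-adjoint for the trace form. It contains $K$. Let $x^\#$ be the quadratic map with $xx^\#=\mathrm Nx$, and define $[x]\in\operatorname{Sym}$ by $[x]v=(x+v)^\#-x^\#-v^\#$. Over a splitting field,
$$u+[x]=\begin{pmatrix}u_1&x_3&x_2\\x_3&u_2&x_1\\x_2&x_1&u_3\end{pmatrix}.$$
Thus $\operatorname{Sym}=K\oplus[K]$ is an orthogonal decomposition, and
$$\operatorname{Tr}([x][x'])=2\operatorname{tr}(xx'),\qquad \det[x]=2\mathrm Nx,\qquad a[x]a=[a^\#x].$$
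Put $B(u,x)=u-\frac12[x]$.

Let $G\simeq\mathrm{GSp}_6$ be the similitude group of the form $\operatorname{tr}(ab'-ba')$ on row vectors in $K\oplus K$. Let $\mathcal P$ be the stabilizer of $0\oplus K$ and $Z$ the centre. The group $G$ contains
$$H=\{h\in\mathrm{GL}_2(K):\det h\in\mathbf G_m\}.$$
Let $B_H$ be its upper triangular subgroup. The element
$$\eta=\mathbf n^-(-1-[1])\,\mathbf n(1/3)$$
carries $0\oplus K$ to $\mathbf Q\oplus\ker(\operatorname{tr})$, and represents the open $H$-orbit on $\mathcal P\backslash G$. The stabilizer is $R=Z\,\mathbf t(\mathbf G_m)\,U^0$, where $U^0=\mathbf n(\ker\operatorname{tr})$.

Now fix a place $v$, put $F=\mathbf Q_v$, and write $K,G,H$ for the corresponding local objects. Let $\nu$ be a unitary character of $F^\times$ and $\nu_s=\nu|\cdot|^s$. Let $\mathcal I(\nu_s)$ be the space of smooth functions on $G$ with
$$f\left(\begin{pmatrix}A&*\\0&\lambda A^{*-1}\end{pmatrix}g\right)=\nu_{s+1}(\lambda^{-3}\det A^2)\,f(g).$$
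For $B\in\operatorname{Sym}$, and for a Whittaker function $W$ on $\mathrm{PGL}_2(K)$, put
$$\mathcal W_B(f)=\int_{\operatorname{Sym}}f(\mathbf w\mathbf n(z))\psi(-\operatorname{Tr}Bz)\,dz,\qquad 
Z(W,f)=\int_{ZU^0\backslash H}W(h)f(\eta h)\,dh .$$
For $a\in F^\times$ we have $f(\eta\mathbf t(a)h)=\nu_{s+1}(a)f(\eta h)$, and $\mathbf t(a)$ scales the measure of $U^0$ by $|a|^2$. Hence
$$Z(W,f)=\int_{R\backslash H}f(\eta h)\int_{F^\times}W(\mathbf t(a)h)\,\nu_{s-1}(a)\,d^\times a\,dh.\tag{2.1}$$

### 2.2. A formula for the zeta integral

For the rest of §2 let $v$ be finite. Let $\alpha$ be any quasi-character of $K^\times$. Define $\theta$ and $\gamma^+$ by (1.1), and put $\theta_s=\theta|\cdot|_K^s$.

For $t=\operatorname{diag}(a,d)\in H$ put $\tau=a/d$ and $\tau^\natural=a^\#/(ad)$. The map $t\mapsto\tau^\natural$ identifies the diagonal torus of $H/Z$ with $K^\times$; its inverse is $x\mapsto\operatorname{diag}(x^{-1},x/\mathrm Nx)$. We have $\mathrm N\tau^\natural=\mathrm N\tau$ and $(\tau^\natural)^2=\mathrm N\tau/\tau$, so
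$$\theta_s(\tau^\natural)=\nu_s(\mathrm N\tau)\,\alpha(\tau).\tag{2.2}$$
Moving $t$ to the left gives
$$\begin{aligned}\rho(t)f\big(\mathbf w\mathbf n(u+[x])\big)&=\nu_{s+1}(\mathrm N\tau)^{-1}f\big(\mathbf w\mathbf n(u/\tau+[x/\tau^\natural])\big),\\ 
\mathcal W_{B(u,x)}(\rho(t)f)&=\nu_s(\mathrm N\tau)^{-1}|\tau|_K\,\mathcal W_{B(\tau u,\tau^\natural x)}(f).\end{aligned}\tag{2.3}$$

Let $\mathcal B(\alpha)$ and $\mathcal B'(\alpha)$ be the representations of $\mathrm{PGL}_2(K)$ induced, without normalization, from $\alpha(\tau)|\tau|_K$ and $\alpha(\tau)^{-1}$. They are dual under $\int_K\phi\phi'(\mathbf n^-(u))\,du$.

For large $n$ let $\phi_n\in\mathcal B'(\alpha)$ be the function supported on the cosets of $\mathbf n^-(v^n\mathfrak o)$, constant on that group, and of integral one. Pairing a given vector of $\mathcal B(\alpha)$ with $\phi_n$, for $n\gg0$, evaluates it at $1$. Put
$$W_n(g)=\int_K\phi_n(\mathbf w\mathbf n(u)g)\psi(-\operatorname{tr}u)\,du,$$
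a stable integral. Finally put
$$M(f)=\int_{K^\times}\mathcal W_{B(0,x)}(f)\,\theta_s(x)^{-1}\,d^\times x,\qquad \operatorname{vol}(\mathfrak o^\times)=1 .$$

**Proposition 2.1.** *Let $f$ be a section of $\mathcal I(\nu_s)$ which is polynomial in $v^{\pm s}$. For $n\gg0$,*
$$Z(W_n,f)\doteq\gamma^+(s,\alpha,\nu)^{-1}M(f)$$
*as rational functions of $v^{-s}$ and of the unramified twists of $\alpha$.*

*Proof.* We first reduce to special sections. The function $B\mapsto\mathcal W_B(f)$ is supported in a lattice, and it is bounded when $\operatorname{Re}s>1$. Twisting $\alpha$ by $|\cdot|_K^c$ twists $\theta$ by $|\cdot|_K^c$. So $M(f)$ converges for all $f$ on a non-empty open set of parameters. By (2.2) and (2.3),
$$M(\rho(\mathbf n(u)t)f)=\alpha(\tau)|\tau|_K\,M(f).$$
The zeta integral defines an $H$-map $\mathcal I(\nu_s)\to\mathcal B(\alpha)$, and $Z(W_n,f)$ is the value at $1$ of the image of $f$. Hence it has the same equivariance.

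By Frobenius reciprocity, such functionals are $H$-invariant pairings on $\mathcal I(\nu_s)\times\mathcal B'(\alpha)$. When $\mathcal B'(\alpha)$ is irreducible, these pairings form a space of dimension at most one, except for finitely many values of $v^{-s}$ [PSR, §3]. This uniqueness and Bernstein's continuation principle [Ba] also show that $Z(W_n,f)$ is rational in all the parameters. The two functionals are therefore proportional, and it remains to find the ratio.

Take $f$ supported in the open cell, with $\Phi(z)=f(\mathbf w\mathbf n(z))$ compactly supported in $K\oplus[K^\times]$. Put $h_0=\mathbf n(-1/3)\mathbf w^{-1}$, so that
$$\eta h_0=-\mathbf w\mathbf n(1+[1]),\qquad \mathbf w\mathbf n(u)h_0=\mathbf n^-(1/3-u).$$
The group $B_H/Z$ acts simply transitively on $K\oplus[K^\times]$. Thus the outer integral in (2.1) runs over $h=h_0\mathbf n(u')t$, with $(u',t)$ in a compact set and with measure $du'\,d^\times t$.

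For such $h$ and $n\gg0$, the function $u\mapsto\phi_n(\mathbf w\mathbf n(u)h)$ is supported in a small neighbourhood of $1/3$. Its integral is $\alpha(\tau)^{-1}|\tau|_K^{-1}$. For $a\in F^\times$ we have
$$W_n(\mathbf t(a)h)=\alpha(a)|a|^3\int_K\phi_n(\mathbf w\mathbf n(u)h)\,\psi(-a\operatorname{tr}u)\,du .$$
Put $\delta=\nu_{s+2}\,\alpha|_{F^\times}$. By Tate's functional equation over $F$, the inner integral in (2.1) is, up to a measure constant,
$$\gamma(0,\delta)^{-1}\int_K\phi_n(\mathbf w\mathbf n(u)h)\,\delta(\operatorname{tr}u)^{-1}du=\gamma(0,\delta)^{-1}\alpha(\tau)^{-1}|\tau|_K^{-1}.$$
Put $\Phi^0(x)=\int_K\Phi(u+[x])\,du$. Using (2.2), (2.3) and the substitution $x=1/\tau^\natural$, we obtain
$$Z(W_n,f)\doteq\gamma(0,\delta)^{-1}\int_{K^\times}\Phi^0(x)\,\theta_{s+1}(x)\,d^\times x .$$
On the other hand $\mathcal W_{B(0,x)}(f)\doteq\widehat{\Phi^0}(x)$. Tate's functional equation over $K$ turns the last integral into $\gamma(s+1,\theta)^{-1}M(f)$, up to a measure constant. ∎

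### 2.3. The $p$-adic sections

Fix $m_0\ge1$ such that $\det B(u,x)\ne0$ for $u\in v^{m_0}\mathfrak o$ and $x\in\mathfrak o^\times$. Let $J$ be a set of primes of $K$ at which $\theta$ is unramified. Put
$$\Psi_J(B(u,x))=\mathbb 1_{v^{m_0}\mathfrak o}(u)\prod_{\mathfrak p\in J}\mathbb 1_{\mathfrak o_{\mathfrak p}}(x_{\mathfrak p})\prod_{\mathfrak p\notin J}(\theta_{\mathfrak p}\mathbb 1_{\mathfrak o_{\mathfrak p}^\times})(x_{\mathfrak p}).$$
By Fourier inversion there is a unique section $f_J$ supported in the open cell with $\mathcal W_B(f_J)=\Psi_J(B)$. Clearly
$$M_J(s):=M(f_J)=\prod_{\mathfrak p\in J}\big(1-\theta(\varpi_{\mathfrak p})^{-1}v^{f_{\mathfrak p}s}\big)^{-1}.\tag{2.4}$$
Note that $\Psi_\emptyset$ is supported on non-singular $B$.

We need one more section. When $K$ and $\nu$ are unramified, let $f^\circ$ be the spherical section with
$$f^\circ(1)=L(2s+2,\nu^2)\,L(4s+2,\nu^4).$$
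For non-singular $B$ one has $\mathcal W_B(f^\circ)=F_B(\nu(v)^2v^{-2s-2})$, where $F_B\in\mathbf Z[X]$ is the Siegel series polynomial. If $v$ is odd and $B$ is the sum of a unimodular hyperbolic plane and a line of valuation $j\geq 0$, then $F_B(X)=\sum_{l=0}^j(v^2X)^l$ [Ki].

Suppose that $v=p$, that $K=\mathbf Q_p^3$, that $\nu$ is unramified with $\nu^2=1$, and that $\theta_i$ is unramified. Define
$$f_{(i)}=\int_{\operatorname{Sym}}f_{\{i\}}(\mathbf w\mathbf n(z))\,\rho(\mathbf n(-z))f^\circ\,dz .$$
Then $\mathcal W_B(f_{(i)})=\Psi_{\{i\}}(B)F_B(p^{-2s-2})$. On the support of $\Psi_{\{i\}}$ two coordinates of $x$ are units, so $B(0,x)$ has the above shape with $j=\operatorname{ord}_px_i$. Summing two geometric series gives
$$M_{(i)}(s):=M(f_{(i)})=\big(1-\theta_i(p)^{-1}p^{s}\big)^{-1}\big(1-\theta_i(p)^{-1}p^{-s}\big)^{-1}.\tag{2.5}$$

From now on $J$ may denote either a set of primes or a symbol $(i)$. Every $f_J$ is fixed by $\mathbf n(\mathfrak d^{-1})$, and by $\mathbf n^-(v^n\mathfrak o)$ for $n\gg0$, uniformly in unramified twists of $\nu$. If $\tau$ is a unit, so is $\tau^\natural$, and (2.2), (2.3) give
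$$\rho(t)f_J=\alpha(\tau)f_J\qquad(\tau\in\mathfrak o^\times).\tag{2.6}$$

## 3. The local zeta integral: the remaining places

### 3.1. Unramified and archimedean places

Let $\ell\notin S$, and let $W$ be the normalized spherical Whittaker function of an unramified generic representation $\pi$. For unramified $\nu$ we have [PSR, Theorem 3.1]
$$Z(W,f^\circ)=L(s+\tfrac12,\operatorname{As}\pi\otimes\nu).$$

At the real place let $f_\infty$ be the section of scalar weight two. We use two known facts.

- If $W$ is the antiholomorphic vector in the discrete series of weight $(2,2,2)$, then $Z(W,f_\infty)$ is finite and non-zero at $s=0$ ([GK, §6], [HY, §4]).
- At $s=0$ and for non-singular $B$, the function $g\mapsto\mathcal W_B(\rho(g)f_\infty)$ on $\mathrm{Sp}_6(\mathbf R)$ vanishes unless $B>0$. For $B>0$ it corresponds to the weight two function $c_\infty e^{2\pi i\operatorname{Tr}(B\mathsf Z)}$ on the Siegel half-space, with $c_\infty\ne0$ independent of $B$ [Sh].

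### 3.2. Ramified places

For an ideal $\mathfrak n$, let $U(\mathfrak n)$ be the group of matrices $\begin{pmatrix}a&b\\c&d\end{pmatrix}$ of unit determinant with $a,d\in\mathfrak o$, $b\in\mathfrak d^{-1}$ and $c\in\mathfrak n\mathfrak d$. The new Whittaker function $W$ of a representation of conductor $\mathfrak n$ is fixed by $U(\mathfrak n)$, and we normalize it by $W(1)=1$. Then $W(\mathbf t(a))$ vanishes unless $a\in\mathfrak o$.

**Lemma 3.1.** *Let $\ell\in S\smallsetminus\{p\}$ and $\nu=\chi_\ell\omega_\ell$, with $\chi_\ell$ unramified. There is a section $f_\ell$, fixed by $U'=H\cap K^\times U(\mathfrak n)$, with the following properties.*

1. *For every such $W$, the integral $Z(W,f_\ell)$ is a non-zero constant independent of $W$, $\chi_\ell$ and $s$.*
2. *At $s=0$, each value of $f_\ell$ is a fixed Laurent polynomial in $\chi_\ell(\ell)$ over $\mathbf Z[\ell^{-1},\omega]$.*

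*Proof.* Choose $u_j\in K$ with $\operatorname{tr}u_j=\ell^{-j}$. Suppose that $u\in\ker\operatorname{tr}$ and that $\mathbf t(a)\mathbf n(u)$ lies in $\mathbf n(u_j)U'\mathbf n(-u_j)$. Then $a$ is a unit, and taking the trace of the upper right entry shows that $a\equiv1\bmod\ell^j$.

Let $\ell^c$ be the conductor of $\omega_\ell$. For $j\ge c$ there is consequently a section $f^j$ supported on $\mathcal P\eta\mathbf n(u_j)U'$ and equal to $1$ on $\eta\mathbf n(u_j)U'$. By (2.1),
$$Z(W,f^j)=C_j\int_{\mathbf Q_\ell^\times}W(\mathbf t(a))\,\psi(a\ell^{-j})\,\nu_{s-1}(a)\,d^\times a,$$
where the $C_j$ are positive volumes with rational ratios.

If $c>0$, take $f_\ell=f^c$. Only units contribute to the integral, which is a non-zero Gauss sum. If $c=0$, the section $C_0^{-1}f^0-C_1^{-1}f^1$ has zeta integral $\ell/(\ell-1)$. Take for $f_\ell$ a multiple of it with integer coefficients. ∎

## 4. A $p$-adic family of Hilbert modular forms

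### 4.1. Hilbert modular forms of weight two

We return to global notation. Let $\mathcal Q$ be either empty or $\{q\}$, where $q\notin S$ splits completely in $K$. For each $\mathfrak q\mid q$ choose a root $\alpha_{\mathfrak q}(q)$ of the Frobenius polynomial of $E$. It is a simple root, because $4q$ is not a square. This defines an unramified character $\alpha_q$ of $K_q^\times$.

Let $\mathfrak N$ be the prime-to-$p$ conductor of $E$. Our tame level is $\mathfrak N$ if $\mathcal Q$ is empty, and $\mathfrak Nq^m$ for a fixed large $m$ otherwise. Let $\mathcal O\subset\mathbf C_p$ be a sufficiently large finite extension of $W(\overline{\mathbf F}_p)$.

A character $\kappa=(\kappa_{\mathfrak p})$ of $\Gamma^r$ defines the character $\prod\kappa_{\mathfrak p}(\langle\mathrm N_{\mathfrak p}\,\cdot\,\rangle)$ of $\mathfrak o_p^\times$, which we also call $\kappa$. For $\kappa$ of finite order let $\mathcal M(\kappa)$ be the space of holomorphic forms of parallel weight two on $\mathrm{PGL}_2(\mathbf A_K)$, of our tame level, on which some $U(p^n)_p$ acts by $\kappa(a/d)$. We write $U$ for the whole level group. Fourier coefficients are normalized by
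$$g(\mathbf n(u)\mathbf t(\tau))=\text{(constant term)}+|\tau|\sum_{\xi\gg0}\mathbf a(\xi\tau_{\rm f},g)\,e^{-2\pi\operatorname{tr}\xi\tau_\infty}\psi(\operatorname{tr}\xi u)\qquad(\tau_\infty\gg0).$$

The operator $\mathbf U(z)$, for $z\in\mathfrak o_p\cap K_p^\times$, replaces $\mathbf a(\tau)$ by $\mathbf a(\tau z)$. The operators at primes dividing the tame level act in the same way. At the other primes $T_{\mathfrak l}$ replaces $\mathbf a(\tau)$, for integral $\tau$, by $\mathbf a(\tau\varpi_{\mathfrak l})+\mathrm N\mathfrak l\cdot\mathbf a(\tau/\varpi_{\mathfrak l})$. Put $e_{\rm ord}=\lim\mathbf U(p)^{n!}$.

In each field factor of $K$ choose a principal prime $(l)$, prime to $S\cup\mathcal Q$, with $l$ totally positive and congruent to $1$ modulo the tame level. An ordinary Eisenstein series for that factor has $T_{(l)}$-eigenvalue $\kappa(l)^{-1}+\mathrm N(l)\kappa(l)$. Hence
$$T_0=\prod_l\big(T_{(l)}-\mathbf U(l)^{-1}-\mathrm N(l)\mathbf U(l)\big)$$
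maps $e_{\rm ord}\mathcal M(\kappa)$ into the cusp forms. Its eigenvalue on the form attached to $E$ is non-zero by Hasse's bound.

### 4.2. The Hida family

Let $\mathbf h$ be Hida's nearly ordinary cuspidal Hecke algebra of our tame level, specialized to trivial central character and base changed to $\Lambda=\mathcal O[[\Gamma^r]]$. When $K$ is not a field, we take the completed tensor product over its factors. We use the following results of [H1, H2].

- The algebra $\mathbf h$ is finite over $\Lambda$. Its fibre at a finite order $\kappa$ is the Hecke algebra of the cusp forms in $e_{\rm ord}\mathcal M(\kappa)$. We call the points of these fibres *classical*.
- The algebra $\mathbf h[1/p]$ is étale over $\Lambda$ at each classical point whose generalized eigenspace is a line. This applies to the point $P_0$ defined by $E$, $\alpha$ and $\alpha_q$.
- Over a small irreducible affine neighbourhood $X$ of $P_0$, each factor of $K$ has a rank two Galois representation interpolating those of the classical points. Let $\alpha:K_p^\times\to\mathcal O(X)^\times$ now denote the character given by the operators $\mathbf U(z)$. Over the fraction field, the restriction at $\mathfrak p$ is an extension of $\alpha_{\mathfrak p}^{-1}(-1)$ by $\alpha_{\mathfrak p}$.

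We take $X$ étale over $\Lambda$ and shrink it as needed. A classical point $P\in X$ gives a normalized eigenform $g_P$, an automorphic representation $\pi_P$, and characters $\alpha_{P,v}$ for $v\in\{p\}\cup\mathcal Q$.

At a prime not dividing $p$, consider the Weil–Deligne representation over $X$. Inertia acts through a finite group, so its type is constant. If the monodromy operator is generically non-zero, the ratio of the Frobenius eigenvalues is that of a Steinberg representation at every point. By purity the monodromy is then non-zero at $P_0$.

We may therefore assume that the inertial type, including the monodromy, is constant on $X$. By local-global compatibility [Ca, Ta], every $\pi_P$ then has tame conductor $\mathfrak N$.

### 4.3. Coordinates

Let $\mathcal X=X\times_\Lambda\operatorname{Spec}\Lambda[[\Gamma]]$. Its points are pairs $(P,\chi)$, and its *origin* is $(P_0,1)$. Writing $\kappa_{\mathfrak p}(z)=z^{k_{\mathfrak p}}$ and $\chi(z)=z^w$, we expand functions on $\mathcal X$ at the origin as power series in $(k,w)$. Put
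$$y_{\mathfrak p}=2k_{\mathfrak p}-\sum_{\mathfrak p'}d_{\mathfrak p'}k_{\mathfrak p'} .$$
The $y_{\mathfrak p}$ are again linear coordinates on the space of $k$.

From now on $\theta=\theta(\alpha,\chi_p\omega_p)$ is a family of characters over $\mathcal X$. For $\mathfrak p\in\Sigma$ its restriction to $\mathfrak o_{\mathfrak p}^\times$ is $\langle\mathrm N_{\mathfrak p}\,\cdot\,\rangle^{w-y_{\mathfrak p}}$. For $J\subset\Sigma$, and for $i\in\Sigma$ in case (d) with $e=2$, define
$$\mathcal H_J=\{w=y_{\mathfrak p}\text{ for all }\mathfrak p\in J\},\qquad \mathcal H_{(i)}=\{w=y_i=0\}.$$
In the latter case $\omega_p$ is unramified and $\omega_p^2=1$ (Lemma 6.1). Each of these spaces corresponds to a torsion-free quotient $\mathcal G_J$ of $\Gamma^{r+1}$, and $f_J$ is defined at every finite order character of $\mathcal G_J$.

More generally, let $\mathcal H$ be any rational linear subspace of the $(k,w)$-space. By étaleness, the part of $\mathcal X$ above the corresponding space of characters has a unique irreducible component through the origin. Classical points are Zariski dense in this component. *Identities on $\mathcal H$ may therefore be checked at the classical points of that component.*

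### 4.4. The pull-back of Eisenstein series

When $\mathcal Q=\emptyset$ we allow only $J=\emptyset$. Let $(\kappa,\chi)$ be a finite order character of $\mathcal G_J$, and put $\nu=\chi\omega$. Form the global section of $\mathcal I(\nu_s)$ with components

- $f_\infty$ at $\infty$, and $f_J$ at $p$;
- $f_\emptyset$ at $q$;
- $f_\ell$ at $\ell\in S\smallsetminus\{p\}$, and $f^\circ$ elsewhere.

It depends on $\alpha$ only through $\kappa$. Its Siegel Eisenstein series is holomorphic at $s=0$, which lies on the unitary axis. Let $\mathbf E$ be the value there.

At one place $v\in\{p,q\}$ the section is $f_\emptyset$, which is supported in the open cell and has non-singular Fourier support. For $g_v\in\mathcal P(\mathbf Q_v)$, the $B$-th Fourier coefficient at $g$ is thus a fixed constant times the product of the local integrals $\mathcal W_B$, and it vanishes for singular $B$. By §3.1 and weak approximation, $\mathbf E$ is a holomorphic form of weight two. We divide it by that constant and by $c_\infty$.

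We next pass from $H$ to $\mathrm{PGL}_2$ over $K$. Define
$$\widetilde{\mathbf E}(zhk)=\mathbf E(h)\kappa(k)\qquad(z\in\mathbf A_K^\times,\ h\in H(\mathbf A),\ k\in U),$$
and extend it by zero. This is well defined by (2.6), the Iwahori factorization and Lemma 3.1. At the other places, $H\cap K_v^\times U_v$ is generated by the centre and by a compact group which fixes the section. Put
$$\mathbf G_{J,\kappa,\chi}(g)=\sum_{a\in K^\times/\mathbf Q^\times K^{\times2}}\widetilde{\mathbf E}(\mathbf t(a)g).$$
The sum is locally finite, by the finiteness of the class group and of $\mathfrak o^\times/\mathfrak o^{\times2}$. The $\mathbf t(a)$ represent $K^\times H(\mathbf Q)\backslash\mathrm{GL}_2(K)$, so $\mathbf G_{J,\kappa,\chi}\in\mathcal M(\kappa)$. If $\varphi$ is a cusp form on which $U$ acts by $\kappa^{-1}$, unfolding gives
$$\int_{\mathrm{PGL}_2(K)\backslash\mathrm{PGL}_2(\mathbf A_K)}\mathbf G_{J,\kappa,\chi}\,\varphi\ \doteq\int_{Z(\mathbf A)H(\mathbf Q)\backslash H(\mathbf A)}\mathbf E\,\varphi .\tag{4.1}$$
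The support of $\widetilde{\mathbf E}$ is contained in the group $\mathbf A_K^\times H(\mathbf A)\mathbf t(\hat{\mathfrak o}^\times)$, which does not depend on the level. So neither $\mathbf G_{J,\kappa,\chi}$ nor the constant in (4.1) changes when the level at $p$ or $q$ is raised.

**Proposition 4.1.** *For each finite idèle $\tau$, the function $(\kappa,\chi)\mapsto\mathbf a(\tau,\mathbf G_{J,\kappa,\chi})$ is given by an element of the group ring $\mathcal O[\mathcal G_J]$.*

*Proof.* By weak approximation it is enough to expand at $\mathbf t(\tau)$ with $\tau_p$ a unit. The finitely many classes $a$ which contribute can be represented by totally positive $p$-adic units. Write $\mathbf t(a\tau)=z\,t\,\mathbf t(k)$, with $t$ diagonal in $H(\mathbf A)$ and $k\in\hat{\mathfrak o}^\times$. The ratio of the entries of $t_p$ is a unit.

There are only finitely many positive definite $B(u,x)$ in a given lattice with given $u$. Hence each Fourier coefficient is a finite sum of terms
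$$(\text{a rational $p$-adic unit})\cdot\kappa(k)\prod_{v<\infty}\mathcal W_B(\rho(t_v)f_v)\big|_{s=0},\qquad B>0 .$$
By (2.6), the factor at $p$ is a value of $\kappa$ times $\Psi_J(B)$, or times $\Psi_{\{i\}}(B)F_B(p^{-2})$ when $J=(i)$. On the support of $\Psi_{\{i\}}$ the form $B$ splits off a unimodular hyperbolic plane, so $F_B(p^{-2})$ is an integer. Thus this factor is an $\mathcal O$-multiple of a group element.

At $\ell\ne p$, the integral $\mathcal W_B$ is computed over a sufficiently large lattice, independent of $\chi$ [Ka]. It is therefore a Laurent polynomial in $\chi_\ell(\ell)=\chi(\langle\ell\rangle)^{-1}$ over $\mathbf Z[\ell^{-1},\omega,\mu_{\ell^\infty}]\subset\mathcal O$. For $f^\circ$ we use instead the integrality of $F_B$. Almost all the factors equal $1$. ∎

## 5. The $p$-adic $L$-functions

### 5.1. Construction and interpolation formulae

For a classical point $P$ put
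$$\Lambda_P(s,\nu)=L^{S\cup\mathcal Q}(s+\tfrac12,\operatorname{As}\pi_P\otimes\nu)\prod_{v\in\{p\}\cup\mathcal Q}\gamma^+(s,\alpha_{P,v},\nu_v)^{-1}.$$

**Proposition 5.1.** *There are regular functions $L_J$ on the part of $\mathcal X$ above $\mathcal H_J$ such that, at classical points,*
$$L_J(P,\chi)=\frac{c_\omega}{\Omega_P}\,\Big[\Lambda_P(s,\chi\omega)\,M_J(s)\Big]_{s=0}.\tag{5.1}$$
*The expression in brackets is holomorphic at $s=0$. For fixed $\mathcal Q$, the constant $c_\omega\neq0$ depends only on $\omega$, and $\Omega_P\neq0$ depends only on $P$.*

*Proof.* Let $T\in\mathbf h$. At any fixed level, $TT_0e_{\rm ord}$ is a polynomial over $\mathcal O$ in the Hecke operators. Consider the function
$$(\kappa,\chi)\longmapsto\mathbf a(1,TT_0e_{\rm ord}\mathbf G_{J,\kappa,\chi}).$$
By Proposition 4.1, its restriction to the characters of any finite quotient of $\mathcal G_J$ comes from the integral group ring of that quotient. So it defines an element of $\mathcal O[[\mathcal G_J]]$, which depends $\Lambda$-linearly on $T$.

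Since $X$ is étale over $\Lambda$, the diagonal is cut out by an idempotent of $\mathbf h\otimes_\Lambda\mathcal O(X)$. Apply the above linear map to this idempotent and divide by the eigenvalue of $T_0$, which we may assume invertible on $X$. This defines $L_J$. Its value at $(P,\chi)$ is the coefficient of $g_P$ in $\mathbf G_{J,\kappa,\chi}$.

To compute this coefficient, let $v\in\{p\}\cup\mathcal Q$. The finite slope vectors of $\pi_{P,v}$ map isomorphically onto the corresponding part of the Jacquet module. Hence there is an embedding $\pi_{P,v}\hookrightarrow\mathcal B(\alpha_{P,v})$. Evaluation at $1$ is an eigenfunctional for the $\mathbf U$-operators, and it does not vanish on the $\alpha_{P,v}$-eigenline.

Let $\varphi\in\pi_P^\vee=\pi_P$ be antiholomorphic at $\infty$, the image of $\phi_n$ at $p$ and $q$, and new at the other primes. For $n\gg0$, integration against $\varphi$ is a non-zero multiple of the coefficient of $g_P$. The multiple depends only on $P$.

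By the unfolding of Garrett and Piatetski-Shapiro–Rallis [Ga, PSR], the right side of (4.1) is the value at $s=0$ of $\prod_vZ(W_v,f_v)$, where $\prod_vW_v$ is the Whittaker function of $\varphi$. Proposition 2.1 and §3 evaluate all the local factors, and give (5.1). ∎

Take $\mathcal Q=J=\emptyset$ and $P=P_0$. This gives the measure $\mu$ and proves (1.2).

From now on $\mathcal Q=\{q\}$. Define
$$\mathbf e_{\mathfrak p}=1-\theta(\varpi_{\mathfrak p})^{-1}\quad(\mathfrak p\in\Sigma),\qquad C=L_\Sigma(0).$$
Each $\mathbf e_{\mathfrak p}$ vanishes at the origin.

**Corollary 5.2.** *For $J\subset\Sigma$ and $\mathfrak p\in\Sigma\smallsetminus J$,*
$$L_J=\mathbf e_{\mathfrak p}L_{J\cup\{\mathfrak p\}}\quad\text{on }\mathcal H_{J\cup\{\mathfrak p\}}.\tag{5.2}$$
*In case* (d) *with $e=2$, and for $i=2,3$,*
$$L_{\{i\}}=\mathbf e_iL_{(i)}\quad\text{on }\mathcal H_{(i)},\qquad L_{(i)}(0)=-C.\tag{5.3}$$

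*Proof.* Insert (2.4) and (2.5) in (5.1). For the last equality, note that at the origin $M_{(i)}(s)/M_\Sigma(s)=(1-p^s)/(1-p^{-s})$, which tends to $-1$. ∎

The effect of the auxiliary prime is harmless. Put
$$D(\chi)=L_q(V\otimes\chi,0)^{-1}\gamma^+(0,\alpha_q,\chi_q\omega_q)^{-1}.$$
This is a Laurent polynomial in $\chi_q(q)$, and $D(1)\ne0$ by Hasse's bound. By (5.1) there is a constant $c\ne0$ such that
$$L_\emptyset(0,w)=c\,D(w)\,L_p(V,w),\qquad C\prod_{\mathfrak p\in\Sigma}f_{\mathfrak p}=c\,D(0)\,\mathcal E^+(V)\frac{L^S(V,0)}{\Omega},$$
where $D$ is now written as a function of $w$. So Theorem A is reduced to the expansion
$$L_\emptyset(0,w)=b\,w^e+O(w^{e+1}),\qquad b=\mathscr L(V)\,C\prod_{\mathfrak p\in\Sigma}f_{\mathfrak p}.\tag{5.4}$$

### 5.2. The functional equation

A prime will denote objects attached to $\omega^{-1}$, such as $\theta'$, $\Sigma'$ and $M'_J$.

**Proposition 5.3.** *Multiply the functions of Proposition 5.1 for $\omega^{-1}$ by a suitable common function, invertible at the origin, and call the results $L'_J$. Then*
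$$L'_\emptyset(k,w)=L_\emptyset(k,-w),\tag{5.5}$$
*and at classical points with $\chi=1$,*
$$L_J'(P,1)=\frac{c_\omega}{\Omega_P}\Big[\Lambda_P(s,\omega)\,M'_J(-s)\Big]_{s=0}.\tag{5.6}$$

*Proof.* The twisted triple product $L$-function satisfies a functional equation [PSR, Ik]. Its local gamma factors are those of the Asai cube of the local Langlands parameters [Ch].

At $v\in\{p\}\cup\mathcal Q$, the semisimplified parameter of $\operatorname{As}\pi_{P,v}$ is the sum of the rank four part occurring in (1.1) and its dual. So the gamma factor of its twist by $\nu=\chi\omega$ at $s+\frac12$ is
$$\pm\,\gamma^+(s,\alpha_{P,v},\nu_v)\big/\gamma^+(-s,\alpha_{P,v},\nu_v^{-1}).$$
The sign is independent of $(P,\chi)$, since $\kappa$ and $\chi$ have odd order. Therefore
$$\Lambda_P(s,\chi\omega)=\mathbf c_P(s,\chi)\,\Lambda_P(-s,\chi^{-1}\omega^{-1}),\tag{5.7}$$
where $\mathbf c_P$ is a fixed sign times the product of the gamma factors at $\infty$ and at $S\smallsetminus\{p\}$.

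We claim that $\mathbf c_P(0,\chi)$ is a regular invertible function $\mathbf c(k,w)$ near the origin. The archimedean factor is a non-zero constant, because the centre is critical. Let $\ell\in S\smallsetminus\{p\}$. By §4.2, the inertia invariants in the kernel of the monodromy form a vector bundle on $X$. The inverse Euler factors at $\ell$ are determinants on such bundles. They are thus regular, and they are non-zero at the origin by purity.

For the epsilon factor, use Clifford theory to write the Weil representation as a sum of representations induced from a fixed representation tensored with an unramified family. The epsilon factor is a constant times a monomial in the determinants of Frobenius on these families and on the inertia invariants modulo the kernel of the monodromy. This proves the claim.

Now use the multiplier $c_\omega c_{\omega^{-1}}^{-1}\mathbf c(k,-w)$. Both formulae follow from (5.1) and (5.7). ∎

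The functions $L'_J$ still satisfy Corollary 5.2, with $L'_{\Sigma'}(0)$ in place of $C$.

## 6. The trivial zero of the twisted triple product

### 6.1. The possible trivial zeros

The characters $\alpha_{\mathfrak p}$ are trivial on elements of norm one. Hence (1.1) gives, throughout the family and with $\nu=\chi_p\omega_p$,
$$\theta_2=(\nu\alpha_1)\circ\mathrm N_2\quad\text{if }(d_i)=(1,2);\qquad 
\theta_2=\frac{\nu\alpha_1\alpha_3}{\alpha_2},\quad\theta_3=\frac{\nu\alpha_1\alpha_2}{\alpha_3}\quad\text{if }r=3.\tag{6.1}$$

**Lemma 6.1.** *If $e>0$, one of the cases* (a)–(e) *holds. If $e\geq2$, then $\omega_p^2=1$, and so $\theta'=\theta$. We have $\Sigma'=\Sigma$, except in case* (d) *with $e=1$, where $\Sigma\sqcup\Sigma'=\{2,3\}$.*

*Proof.* Let $g$ be the total degree of the primes above $p$ of good reduction. At the origin, the complex absolute value of $\theta(\varpi_{\mathfrak p})$ is $p^{f_{\mathfrak p}g/2}$ if $\mathfrak p$ is multiplicative, and $p^{f_{\mathfrak p}(g-2)/2}$ if it is good. So $g=0$ or $g=2$.

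If $g=0$, then $\alpha^2=1$. Thus $\theta=(\omega_p\alpha|_{\mathbf Q_p^\times})\circ\mathrm N$ and $\theta'=\theta^{-1}$. If $\Sigma$ contains a prime of degree one, then $\omega_p=\alpha|_{\mathbf Q_p^\times}$, and $\Sigma$ contains every prime. This leaves (a), (b), (c) and (e).

If $g=2$, there is exactly one multiplicative prime $\mathfrak p_1$. It has degree one and is not in $\Sigma$, so we are in case (b) or (d). The remaining assertions follow from (6.1) and $\alpha_1^2=1$. ∎

### 6.2. Derivatives of the Euler factors

There are linear forms $m_{\mathfrak p}(k)$ such that, for $z\in K_{\mathfrak p}^\times$,
$$\frac{\alpha_{\mathfrak p}(z)}{\alpha_{P_0,\mathfrak p}(z)}=1+k_{\mathfrak p}\log_p\mathrm N_{\mathfrak p}z-m_{\mathfrak p}(k)\operatorname{ord}_p\mathrm N_{\mathfrak p}z+O(k^2).$$
Since $\chi_p(p)=1$, the linear part of $\mathbf e_{\mathfrak p}$ on $\mathcal H_{\{\mathfrak p\}}$ is
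$$\epsilon_{\mathfrak p}=f_{\mathfrak p}\Big(2m_{\mathfrak p}-\sum_{\mathfrak p'}d_{\mathfrak p'}m_{\mathfrak p'}\Big).\tag{6.2}$$
The same formula holds for $\omega^{-1}$. The next lemma is the cup product argument of [GS].

**Lemma 6.2.** *If $E$ is multiplicative at $\mathfrak p$, then $m_{\mathfrak p}=\mathscr L_{\mathfrak p}k_{\mathfrak p}$. Moreover $\alpha_{\mathfrak p}$ is constant on $k_{\mathfrak p}=0$.*

*Proof.* Let $(A,\mathfrak m)$ be the completed local ring of $X$ at $P_0$. The characters $\alpha_{\mathfrak p}$ and $\alpha_{\mathfrak p}^{-1}(-1)$ are distinct modulo $\mathfrak m$, so the stable line is a direct summand over $A$. We obtain a class in $H^1(K_{\mathfrak p},A(\alpha_{\mathfrak p}^2)(1))$. It reduces to a non-zero multiple of the Kummer class of $q_{\mathfrak p}$.

Let $I\subset\mathfrak m$ be the ideal generated by the values of $\alpha_{\mathfrak p}^2-1$. The obstruction to lifting our class from $A/I$ to $A/\mathfrak mI$ vanishes. Up to a non-zero scalar, it is the cup product of $q_{\mathfrak p}$ with the homomorphism $\alpha_{\mathfrak p}^2-1$, which takes values in $I/\mathfrak mI$. Local class field theory gives
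$$\alpha_{\mathfrak p}(q_{\mathfrak p})^2-1\in\mathfrak mI .$$
Modulo $\mathfrak m^2$ this is the first assertion.

Modulo $k_{\mathfrak p}$ the character $\alpha_{\mathfrak p}$ is unramified. As $q_{\mathfrak p}$ has non-zero valuation, $\alpha_{\mathfrak p}(q_{\mathfrak p})^2-1$ generates the image of $I$. That image is zero by Nakayama's lemma, which proves the second assertion. ∎

### 6.3. The order of vanishing and simple zeros

**Lemma 6.3.** *For $J\subset\Sigma$, the function $L_J$ vanishes at the origin to order at least $e-\#J$. The same holds for $L'_J$ with $J\subset\Sigma'$, and $L'_{\Sigma'}(0)=(-1)^eC$.*

*Proof.* We use descending induction on $J$. Put $j=e-\#J$. By (5.2), $L_J$ vanishes to order at least $j$ on each of $j$ distinct hyperplanes of $\mathcal H_J$. A homogeneous form of degree less than $j$ which vanishes on $j$ hyperplanes is zero.

The last assertion follows from (5.6), since $M'_{\Sigma'}(-s)/M_\Sigma(s)\to(-1)^e$ at the origin. ∎

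It remains to compute $b$ in (5.4). Suppose first that $e=1$, and write $\Sigma=\{\mathfrak p\}$ and $\Sigma'=\{\mathfrak p'\}$. Let $bw+l(k)$ be the linear part of $L_\emptyset$. Restrict it to $w=y_{\mathfrak p}$ and, using (5.5), to $w=-y_{\mathfrak p'}$. This gives
$$by_{\mathfrak p}+l=C\epsilon_{\mathfrak p},\qquad -by_{\mathfrak p'}+l=-C\epsilon_{\mathfrak p'},$$
so that $b(y_{\mathfrak p}+y_{\mathfrak p'})=C(\epsilon_{\mathfrak p}+\epsilon_{\mathfrak p'})$. By (6.2) and Lemma 6.2,
$$\begin{aligned}
r=1:&\qquad y_1=-k_1, &&\epsilon_1=f_1\mathscr L_1y_1;\\
r=2:&\qquad y_2=-k_1, &&\epsilon_2=f_2\mathscr L_1y_2;\\
r=3:&\qquad y_2+y_3=-2k_1,\quad &&\epsilon_2+\epsilon_3=\mathscr L_1(y_2+y_3).
\end{aligned}\tag{6.3}$$
The forms $m_{\mathfrak p}$ at good primes have cancelled. This proves (5.4) when $e=1$.

### 6.4. Multiple zeros

Let $e\geq2$, so that $\theta'=\theta$. Put
$$F_J=\tfrac12\big(L_J+(-1)^eL'_J\big).$$
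For $J\subset\Sigma$ let $Q_J$ be the homogeneous part of $F_J$ of degree $e-\#J$. By (5.2), (5.5) and Lemma 6.3,
$$Q_\Sigma=C,\qquad Q_J|_{\mathcal H_{J\cup\{\mathfrak p\}}}=\epsilon_{\mathfrak p}Q_{J\cup\{\mathfrak p\}},\qquad Q_\emptyset(k,-w)=(-1)^eQ_\emptyset(k,w).$$
The coefficient of $w^e$ in $Q_\emptyset$ is $b$. Hence
$$Q_\emptyset=w^{e-2}\big(bw^2+\Pi(k)\big)$$
for a quadratic form $\Pi$. By (5.6) and (2.4), at classical points we also have
$$L'_J(P,1)=(-1)^{j}L_J(P,1),\qquad j=\#\{\mathfrak p\in J:\theta_{\mathfrak p}=1\text{ at }(P,1)\}.\tag{6.4}$$

**Case (c).** We use $(y_1,y_2)$ as coordinates on each $\mathcal H_{\{i\}}$. Since $k_1=-y_2$ and $2k_2=-y_1-y_2$,
$$\epsilon_1=\mathscr L_2y_1+(\mathscr L_2-\mathscr L_1)y_2,\qquad \epsilon_2=f_2\mathscr L_1y_2 .$$
On the line $w=y_2=0$ we have $k_1=0$, so $\theta_2=1$ by (6.1) and Lemma 6.2. By (6.4), $F_{\{2\}}$ vanishes on this line. On $y_1=y_2$ we have $Q_{\{2\}}=C\epsilon_1$ and $Q_{\{1\}}=C\epsilon_2$. Therefore
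$$Q_{\{2\}}=C(2\mathscr L_2-\mathscr L_1)y_2,\qquad Q_{\{1\}}=ay_1+(f_2C\mathscr L_1-a)y_2$$
for some constant $a$. Restricting $Q_\emptyset$ to the two hyperplanes and subtracting gives
$$b(y_1^2-y_2^2)=\epsilon_1Q_{\{1\}}-\epsilon_2Q_{\{2\}} .$$
The coefficients of $y_1^2$ and $y_1y_2$ yield $b=a\mathscr L_2$ and $\mathscr L_1(f_2C\mathscr L_2-a)=0$. The period $q_1\in\mathbf Q_p$ is transcendental [BDGP], so $\mathscr L_1\ne0$. Hence $b=f_2C\mathscr L_2^2$.

**Case (d) with $e=2$.** We use $(y_1,y_2,y_3)$ as coordinates on each $\mathcal H_{\{i\}}$. The form $Q_{\{2\}}$ equals $C\epsilon_3$ on $y_2=y_3$, so
$$Q_{\{2\}}=C\epsilon_3+a(y_2-y_3)$$
for some $a$. By (5.3), applied to $\omega$ and to $\omega^{-1}$, it equals $-C\epsilon_2$ on $y_2=0$. Together with (6.3) this gives $a=C\mathscr L_1$. In the same way,
$$Q_{\{3\}}=C\epsilon_2+C\mathscr L_1(y_3-y_2).$$
Consequently
$$b(y_2^2-y_3^2)=\epsilon_2Q_{\{2\}}-\epsilon_3Q_{\{3\}}=C\mathscr L_1(y_2-y_3)(\epsilon_2+\epsilon_3)=C\mathscr L_1^2(y_2^2-y_3^2).$$
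Hence $b=C\mathscr L_1^2$.

**Case (e).** The plane $\mathcal H_{\{2,3\}}$ consists of the points with $k=(-w,z,z)$. On its line $w=0$ we have $\theta_2\theta_3=\omega_p^2\alpha_1^2=1$, by (6.1) and Lemma 6.2. So $j$ is even in (6.4), and $F_{\{2,3\}}$ vanishes on that line.

Put $\beta_i=\mathscr L_1+\mathscr L_2+\mathscr L_3-2\mathscr L_i$. On $\mathcal H_\Sigma$ we have $k=(-w,-w,-w)$ and $\epsilon_1=\beta_1w$. It follows that $Q_{\{2,3\}}=C\beta_1w$. Dividing $Q_\emptyset=\epsilon_2\epsilon_3Q_{\{2,3\}}$ by $w$, we get
$$bw^2+\Pi(-w,z,z)=C\beta_1\big(\mathscr L_1^2w^2-(\mathscr L_2-\mathscr L_3)^2z^2\big).$$
We conclude as in [HY, §8.4]. Write $\Pi=\sum_ia_ik_i^2+\sum_{i<j}a_{ij}k_ik_j$. Then
$$b+a_1=C\beta_1\mathscr L_1^2,\qquad a_{12}+a_{13}=0,\qquad a_2+a_3+a_{23}=-C\beta_1(\mathscr L_2-\mathscr L_3)^2,$$
and the same equations hold after permuting the indices. The three middle equations force every $a_{ij}$ to vanish. Thus
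$$2b=C\big(\beta_2\mathscr L_2^2+\beta_3\mathscr L_3^2+\beta_1(\mathscr L_2-\mathscr L_3)^2\big)=2C\mathscr L_1\mathscr L_2\mathscr L_3 .$$

This proves (5.4) in every case, and with it Theorem A. ∎

### 6.5. Comparison with Greenberg's invariant

The exceptional subquotient of $V$ at $p$ is an extension of $e$ copies of the trivial character by $e$ copies of the cyclotomic character. It is described by an $e\times e$ matrix $\mathbf q$ of Kummer classes. When $\operatorname{ord}_p\mathbf q$ is invertible, the invariant of [Gr] is local and equals
$$\det(\log_p\mathbf q)/\det(\operatorname{ord}_p\mathbf q).$$
This expression also makes sense when $K$ or $\omega$ ramifies at $p$.

Over a splitting field of $K_p$, let $c_1,c_2,c_3$ be the extension classes of the ordinary filtrations on the three conjugates of $H^1(E)$. The extension between the two rank three graded pieces of $V$ has matrix
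$$\begin{pmatrix}0&c_3&c_2\\c_3&0&c_1\\c_2&c_1&0\end{pmatrix}.$$
Project this matrix to the exceptional lines, writing Kummer classes additively. Up to rescaling the basis vectors, we find the following.

- In case (a), $\mathbf q=c_1+c_2+c_3$, the class of $\mathrm N_1q_1$.
- In case (b), and in case (d) with $e=1$, $\mathbf q=c_1$.
- In case (c), $\mathbf q=\begin{pmatrix}0&c_2+c_3\\c_2+c_3&2c_1\end{pmatrix}$, where $c_2+c_3$ is the class of $\mathrm N_2q_2$.
- In case (d) with $e=2$, $\mathbf q=\begin{pmatrix}0&c_1\\c_1&0\end{pmatrix}$.
- In case (e), $\mathbf q$ is the whole matrix.

In each case $\operatorname{ord}_p\mathbf q$ is invertible, and the ratio of determinants is the entry $\mathscr L(V)$ of the table in §1.3.
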